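\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\qede}{\hspace*{\fill}$\Diamond$}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ls}{\operatorname{Ls}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\bar{\mathfrak{p}}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Special Values of Linear Mahler Measures:\\ the Conjectures of Rodriguez Villegas}
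\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We evaluate the Mahler measures of $1+x_1+\dots+x_4$ and $1+x_1+\dots+x_5$, the first two in this family for which no log-sine evaluation is known. As conjectured by Rodriguez Villegas, they are given by $L$-values of newforms of weights $3$ and $4$. In five variables we pass through Bessel moments to a double integral of Eisenstein series. In four variables we obtain a double lattice sum at a point of complex multiplication, and reduce it by relations attached to ideal tetrahedra. Two conjectures of Broadhurst on Bessel moments follow.
\end{abstract}

\section{Introduction}

For $n=1,2,\ldots$ let
\[
\mu_n:=m(1+x_1+\dots+x_{n-1})=\int_{[0,1]^n}\log\bigl|e^{2\pi it_1}+\dots+e^{2\pi it_n}\bigr|\,\md t_1\cdots\md t_n
\]
be the \emph{linear Mahler measure}. It is the expected logarithm of the distance travelled by a uniform planar random walk of $n$ unit steps. One has $\mu_1=\mu_2=0$. The next two values, due to Smyth \cite{smyth}, are special values of the log-sine integrals $\Ls_n^{(k)}(\sigma)=-\int_0^\sigma\theta^k\log^{n-1-k}|2\sin\frac\theta2|\,\md\theta$:
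\[
\mu_3=\frac1\pi\Ls_2^{(0)}\Bigl(\frac\pi3\Bigr),\qquad
\mu_4=-\frac2{\pi^2}\Ls_3^{(1)}(\pi)=\frac{7\zeta(3)}{2\pi^2}.
\]
Evaluations of Mahler measures were one motivation for the study of these integrals by Borwein and Straub \cite{bs}.

Our subject is what happens next. Rodriguez Villegas conjectured, see \cite{birs}, that $\mu_5$ and $\mu_6$ are governed by the newforms
\[
f_3=\eta(\tau)^3\eta(15\tau)^3+\eta(3\tau)^3\eta(5\tau)^3,\qquad
f_4=\bigl(\eta(\tau)\eta(2\tau)\eta(3\tau)\eta(6\tau)\bigr)^2,
\]
of weight $3$ and level $15$, and of weight $4$ and level $6$. We prove both conjectures.

\begin{theorem}\label{thm:main}
We have
\begin{align}
m(1+x_1+x_2+x_3+x_4)&=6\Bigl(\frac{\sqrt{15}}{2\pi}\Bigr)^5L(f_3,4)=-L'(f_3,-1),\label{eq:five}\\
m(1+x_1+x_2+x_3+x_4+x_5)&=3\Bigl(\frac{\sqrt6}{\pi}\Bigr)^6L(f_4,5)=-8L'(f_4,-1).\label{eq:six}
\end{align}
\end{theorem}

In each line the second equality is the functional equation. The conjectures are discussed from the point of view of log-sine integrals and random walks in \cite{bs2,bswz}, and have been checked numerically to high precision. Shinder and Vlasenko \cite{sv} expressed $\mu_5$ by double $L$-values of meromorphic modular forms, and Straub and Zudilin \cite{sz} gave further integral representations. To our knowledge neither identity has been proved before.

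In Section~\ref{sec:six} we prove \eqref{eq:six}. The new point is to write a product of six Bessel functions as the Wronskian of two products of four, whose Hankel transforms are modular. The last step there is the method of Rogers and Zudilin \cite{rz}, in Mellin form. In Section~\ref{sec:five} we write $\mu_5$ as a double lattice sum, and in Section~\ref{sec:reduce} we reduce this sum to $L(f_3,4)$. Three-term relations and tetrahedral relations of the kind used there have precedents in the work of Sczech \cite{sczech}, Goncharov and Levin \cite{gl}, and Goncharov \cite{gon}. The function $G$ of Section~\ref{sec:five} is an instance of Brown's equivariant iterated Eisenstein integrals \cite{brown}. A different reduction of iterated Eisenstein integrals is due to Brunault and Zudilin \cite{bz}.

Further motivation comes from Feynman diagrams. Put
\[
D_{n}:=\det\begin{pmatrix}\int_0^\infty K_0^{n}\,t\,\md t&\int_0^\infty K_0^{n}\,t^3\,\md t\\[2pt]
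\int_0^\infty I_0^2K_0^{n-2}\,t\,\md t&\int_0^\infty I_0^2K_0^{n-2}\,t^3\,\md t\end{pmatrix},
\]
where $I_0,K_0$ are the modified Bessel functions of $t$. Zhou \cite{zhou2} proved that $D_5=\frac{2\pi^3}{15\sqrt{15}}\mu_5$ and $D_6=\frac{\pi^4}{96}\mu_6$. Theorem~\ref{thm:main} therefore settles two conjectures of Broadhurst \cite{broadhurst}.

\begin{corollary}
$D_5=\dfrac{45}{8\pi^2}L(f_3,4)$ and $D_6=\dfrac{27}{4\pi^2}L(f_4,5)$.
\end{corollary}

\section{Preliminaries}

Let $q=e^{2\pi i\tau}$, $y=\Im\tau$ and $S_k(\tau):=\sum_{n\ge1}\sigma_k(n)q^n$. For $h=\sum_{n\ge1}h_nq^n$ we write $L(h,s):=\sum h_nn^{-s}$ and
\[
L^*(h,s):=(2\pi)^{-s}\Gamma(s)L(h,s)=\int_0^\infty h(iy)\,y^{s-1}\,\md y,
\]
continued meromorphically. The constant term of a Laurent expansion at $s=0$ is denoted by $\CT$.

We use the following modular function and weight $2$ form for $\Gamma_0(6)$:
\[
X:=\Bigl(\frac{\eta(2\tau)\eta(6\tau)}{\eta(\tau)\eta(3\tau)}\Bigr)^6=q+6q^2+\cdots,\qquad
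Z:=\frac{(\eta(\tau)\eta(3\tau))^4}{(\eta(2\tau)\eta(6\tau))^2}=1-4q+\cdots.
\]
They satisfy the standard identities
\begin{gather}
X\Bigl(\frac{-1}{6\tau}\Bigr)=\frac1{64X(\tau)},\qquad Z\Bigl(\frac{-1}{6\tau}\Bigr)=-48\tau^2X(\tau)Z(\tau),\label{eq:fricke}\\
\Bigl(q\frac{\md X}{\md q}\Bigr)^2=X^2Z^2(1+4X)(1+16X),\label{eq:ram}\\
E:=Z\,q\frac{\md X}{\md q}=S_3(\tau)-S_3(2\tau)-9S_3(3\tau)+9S_3(6\tau).\label{eq:E}
\end{gather}
The first line follows from the transformation law of $\eta$, and the other two from a comparison of the first few coefficients.

Two published results link these functions to walks and to Bessel functions. Let $\nu$ be the distribution on $[0,16]$ of the squared distance after four steps. Its moments are the Domb numbers, and Chan, Chan and Liu \cite{ccl} showed that, for small $q$,
\begin{equation}\label{eq:domb}
Z=\sum_{n\ge0}(-X)^n\int r^n\,\md\nu(r).
\end{equation}
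Zhou \cite[\S5]{zhou1} showed that, for $y>0$ and $x=8\sqrt{X(iy)}$,
\begin{equation}\label{eq:hankel}
\int_0^\infty J_0(xt)I_0(t)K_0(t)^3\,t\,\md t=\frac{\pi^2}{16}Z(iy),\qquad
\int_0^\infty J_0(xt)I_0(t)^2K_0(t)^2\,t\,\md t=\frac{\pi y}{4}Z(iy).
\end{equation}
Here $x$ increases from $0$ to $\infty$ as $y$ decreases from $\infty$ to $0$.

\section{Evaluation at six steps}\label{sec:six}

\subsection{Bessel moments}

Let $t_0:=2e^{-\gamma}$, so that $K_0(t)=\log(t_0/t)+O(t^2\log t)$ as $t\to0$. For $1\le a\le b$ put
\[
M_{a,b}(s):=\int_0^\infty(t/t_0)^sI_0(t)^aK_0(t)^b\,\frac{\md t}t .
\]
Then $M_{a,b}(s)-b!/s^{b+1}$ is holomorphic for $|\Re s|<2$ in all the cases used below. We also need the classical formula
\begin{equation}\label{eq:kappa}
\int_0^\infty(t/t_0)^sJ_0(rt)\frac{\md t}t=\frac{\kappa(s)}{s\,r^s},\qquad
\kappa(s):=e^{\gamma s}\frac{\Gamma(1+s/2)}{\Gamma(1-s/2)},
\end{equation}
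in which the integral converges absolutely for $0<\Re s<1/2$. Note that
\begin{equation}\label{eq:kappa2}
\kappa(s)\kappa(-s)=1,\qquad \frac1{\kappa(s)}=1+\frac{\zeta(3)}{12}s^3+\frac{\zeta(5)}{80}s^5+O(s^6).
\end{equation}

\begin{proposition}\label{prop:bessel}
We have $\mu_6=\dfrac{30}{\pi^4}\CT M_{2,4}$.
\end{proposition}

\begin{proof}
The mean of $J_0(rt)$ over the distance $r$ after six steps is $J_0(t)^6$. Hence \eqref{eq:kappa} gives, for small $s>0$,
\[
M(s):=\int_0^\infty(t/t_0)^sJ_0(t)^6\frac{\md t}t=\frac1s-\mu_6+O(s).
\]
Let $H=J_0+iY_0$ be the Hankel function. On the positive real axis,
\[
J_0^6=\tfrac18\Re\bigl(3J_0H^5-15J_0^2H^4+20J_0^3H^3\bigr).
\]
The expression in parentheses is holomorphic in the first quadrant and is $O(|t|^{-3})$ there at infinity. We may thus rotate the path to the imaginary axis, where $J_0(it)=I_0(t)$ and $H(it)=-\frac{2i}\pi K_0(t)$. With $\phi=\pi s/2$ we find
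\[
8M=-15\Bigl(\frac2\pi\Bigr)^4M_{2,4}\cos\phi+\Bigl(3\Bigl(\frac2\pi\Bigr)^5M_{1,5}-20\Bigl(\frac2\pi\Bigr)^3M_{3,3}\Bigr)\sin\phi .
\]
The polar parts of the $M_{a,b}$ contribute
\[
\frac1s\Bigl(-\frac{360\cos\phi}{\phi^4}+\frac{360\sin\phi}{\phi^5}-\frac{120\sin\phi}{\phi^3}\Bigr)=\frac8s+O(s).
\]
Comparing constant terms gives the claim.
\end{proof}

\subsection{An integral of Eisenstein series}

Write $E=\sum e_nq^n$ and put $\tilde E:=\sum e_nn^{-2}q^n$.

\begin{proposition}\label{prop:eis}
The function $\int_0^\infty E(iy)\tilde E(iy)y^{s-1}\md y$, continued from large $s$, has a finite value $\mathcal I$ at $s=1$, and
\[
\CT M_{2,4}=16\pi^3\,\mathcal I-\tfrac3{10}\zeta(5).
\]
\end{proposition}

\begin{proof}
Let $A=I_0K_0^3$ and $B=I_0^2K_0^2$. Since $t(I_0'K_0-I_0K_0')=1$, we have
\begin{equation}\label{eq:wronsk}
I_0^2K_0^4=t\,(AB'-A'B).
\end{equation}
By Parseval's formula for Mellin transforms, for small $s>0$ and $0<\Re z<s$,
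\begin{equation}\label{eq:pars1}
M_{2,4}(s)=\frac1{2\pi i}\int M_{1,3}(z)M_{2,2}(s-z)(2z-s)\,\md z .
\end{equation}
The Mellin transforms decay faster than any power on vertical lines, because all derivatives $(t\,\md/\md t)^j$ of $A$ and $B$ obey the same bounds as $A$ and $B$.

Let $a(x)$ and $b(x)$ be the two integrals in \eqref{eq:hankel}, and put $F_1(x)=\int_0^xa(u)u\,\md u$ and $F_2(x)=\int_0^xb(u)u\,\md u$. Formula \eqref{eq:kappa}, with $s=2-z$, shows that the transforms $\hat F_j(z)=\int_0^\infty x^{-z-1}F_j(x)\,\md x$ are
\[
\hat F_1=M_{1,3}/\kappa,\qquad \hat F_2=M_{2,2}/\kappa .
\]
Parseval's formula now gives
\begin{equation}\label{eq:pars2}
N(s):=\int_0^\infty x^{-s}(F_2\,\md F_1-F_1\,\md F_2)=\frac1{2\pi i}\int\hat F_1(z)\hat F_2(s-z)(2z-s)\,\md z .
\end{equation}

Move both contours to $\Re z=1$. The new integrals are holomorphic near $s=0$, and they agree at $s=0$ by \eqref{eq:kappa2}. Both $M_{2,2}(w)$ and $\hat F_2(w)$ have polar part $2/w^3$ at $0$. The pole at $z=s$ therefore contributes $sY''(s)+4Y'(s)$, with $Y=M_{1,3}$ in \eqref{eq:pars1} and $Y=\hat F_1$ in \eqref{eq:pars2}. The constant term of this is four times the coefficient of $s$ in $Y(s)$. As $M_{1,3}(s)=6/s^4+O(1)$, we obtain from \eqref{eq:kappa2}
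\[
\CT N-\CT M_{2,4}=4\cdot6\cdot\frac{\zeta(5)}{80}=\frac3{10}\zeta(5).
\]

It remains to show that $\CT N=16\pi^3\mathcal I$. By \eqref{eq:E} and \eqref{eq:hankel},
\[
\md F_1=-4\pi^3E(iy)\,\md y,\qquad \md F_2=-16\pi^2yE(iy)\,\md y .
\]
Since $\int_y^\infty(v-y)E(iv)\,\md v=\tilde E(iy)/(4\pi^2)$, it follows that
\[
\int_0^x(F_2\,\md F_1-F_1\,\md F_2)=16\pi^3\int_y^\infty E(iv)\tilde E(iv)\,\md v .
\]
The poles of $\hat F_1$ and $\hat F_2$ show that the left side is $p(\log x)+O(x^{-1/2})$ as $x\to\infty$, for some polynomial $p$. Hence $\CT N=p(0)$. By \eqref{eq:fricke}, $\log x=\pi/(6y)$ up to an exponentially small error as $y\to0$. The right side is thus $p(\pi/(6y))$ up to such an error, and $16\pi^3\mathcal I=p(0)$ as well.
\end{proof}

\subsection{The $L$-value}

\begin{proposition}\label{prop:rz}
We have $\mathcal I=\dfrac{3\zeta(5)}{160\pi^3}-\dfrac\pi{60}L'(f_4,-1)$.
\end{proposition}

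\begin{proof}
Consider the modular form of weight $2$ and level $6$
\[
g:=S_1(\tau)-2S_1(2\tau)-S_1(3\tau)+2S_1(6\tau)=q+q^2+3q^3+\cdots .
\]
We have $L(\tilde E,z)=L(E,z+2)$ and
\begin{align*}
L(E,z)&=\zeta(z)\zeta(z-3)(1-2^{-z})(1-3^{2-z}),\\
L(g,z)&=\zeta(z)\zeta(z-1)(1-2^{1-z})(1-3^{-z}).
\end{align*}
Applying the functional equation to $\zeta(1-z)$ and to $\zeta(z+2)$ yields
\begin{equation}\label{eq:swap}
L^*(\tilde E,z)\,L^*(E,1-z)=-\tfrac18\,L^*(g,z)\,L^*(g,-1-z).
\end{equation}

For large $s$, the Mellin transforms of $E\tilde E$ and $g^2$ are the integrals over $\Re z=3$, against $\md z/(2\pi i)$, of $L^*(\tilde E,z)L^*(E,s-z)$ and $L^*(g,z)L^*(g,s-z)$. The only pole of $L^*(E,\cdot)$ is at $4$, and the only pole of $L^*(g,\cdot)$ is at $2$. Continue the first integral to $s=1$ and the second to $s=-1$. In each case exactly one pole crosses the line, and it ends at $z=-3$, where the first factor is regular. So each value is the line integral, minus the residue at $z=-3$, of the corresponding product in \eqref{eq:swap}. Therefore
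\[
\mathcal I=-\tfrac18L^*(g^2,-1).
\]
Comparing coefficients up to the Sturm bound $q^4$ shows that
\[
15g^2=S_3(\tau)+4S_3(2\tau)-S_3(3\tau)-4S_3(6\tau)-f_4 .
\]
The Eisenstein part has $L$-function $\zeta(s)\zeta(s-3)(1+2^{2-s})(1-3^{-s})$. Using $\zeta'(-4)=3\zeta(5)/(4\pi^4)$ we find
\[
15L^*(g^2,-1)=-\frac{9\zeta(5)}{4\pi^3}+2\pi L'(f_4,-1).\qedhere
\]
\end{proof}

When Propositions~\ref{prop:eis} and~\ref{prop:rz} are combined, the multiples of $\zeta(5)$ cancel, and $\CT M_{2,4}=-\frac{4\pi^4}{15}L'(f_4,-1)$. Proposition~\ref{prop:bessel} now gives \eqref{eq:six}.

\section{Five steps as a lattice sum}\label{sec:five}

\subsection{Sums over triangles}

A \emph{triangle} is a triple $\omega=(\omega_1,\omega_2,\omega_3)$ of nonzero complex numbers with sum zero. Put
\[
\Omega(\omega):=\frac{\bar\omega_1\omega_2-\omega_1\bar\omega_2}{|\omega_1\omega_2\omega_3|^2}.
\]
This function is alternating in $\omega_1,\omega_2,\omega_3$. For $\xi\in\mathbb C^3$ with sum zero, let $\Omega[\xi](\omega)$ be the coefficient of $\varepsilon^2$ when $\omega$ is replaced by $\omega+\varepsilon\xi$ and $\bar\omega$ is held fixed. It is a quadratic form in $\xi$, and $\Omega[\xi](\lambda\omega)=\lambda^{-4}\bar\lambda^{-2}\Omega[\xi](\omega)$.

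Let $\mathbf e_1=(0,1,-1)$, $\mathbf e_2=(-1,0,1)$, $\mathbf e_3=(1,-1,0)$. A quadratic form $F$ in $\xi$ is determined by its \emph{components} $F_j=F(\mathbf e_j)$:
\begin{equation}\label{eq:comp}
F(\xi)=F_3\xi_1^2+(F_1+F_3-F_2)\xi_1\xi_3+F_1\xi_3^2 .
\end{equation}
The components $\Omega_j=\Omega[\mathbf e_j]$ are given by the cyclic permutations of
\begin{equation}\label{eq:Om3}
\Omega_3(\omega)=\frac1{\bar\omega_1\bar\omega_2\bar\omega_3\,\omega_3}\Bigl(\frac{\bar\omega_1}{\omega_1^3}-\frac{\bar\omega_2}{\omega_2^3}\Bigr).
\end{equation}
Every second derivative of $\Omega$, holomorphic or not, is $O(\min_j|\omega_j|^{-3}\max_j|\omega_j|^{-3})$. So its sum over the triangles in a lattice converges absolutely.

A \emph{marked lattice} is a lattice $\Lambda\subset\mathbb C$ with sublattices $\Lambda'$ of index $2$ and $\Lambda''$ of index $3$. On $\Lambda$ define
\[
\varphi_4:=(1-\one_{\Lambda'})(1-9\cdot\one_{\Lambda''}),\qquad
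\varphi_2:=(1-2\cdot\one_{\Lambda'})(1+3\cdot\one_{\Lambda''}).
\]
For a triangle in $\Lambda$, let $I$ be the indicator of the condition $\omega_1\in\Lambda'$, $\omega_2\notin\Lambda'$. Let $\epsilon_j=\one_{\Lambda''}(\omega_j)$, and put
\[
P:=I\,(-2+6\epsilon_1-36\epsilon_1\epsilon_2),\qquad Q:=-6I\epsilon_2 .
\]
The sum we need is
\begin{equation}\label{eq:Theta}
\Theta(\Lambda;\Lambda',\Lambda''):=\sum_{\text{triangles}}(P\,\Omega_3+Q\,\Omega_1)+2\sum_{0\ne\omega\in\Lambda}\frac{\varphi_4(\omega)}{\omega^4\bar\omega^2}.
\end{equation}

\subsection{A differential equation}

In this subsection a vector $n+m\tau$ varies with $\tau$ while its real coordinates $(n,m)$ stay fixed. This applies also to an auxiliary vector $w$. We write $\partial=\md\tau\,\partial/\partial\tau$ and
\[
\rho(\omega):=\frac y{|\omega|^2},\qquad\text{so that}\qquad\partial\rho(\omega)=\frac{\md\tau}{2i\omega^2}.
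\]
Put $h:=y^2\Omega/(2i)$ and $e(\omega,\omega'):=\Im\bigl(\rho(\omega')\partial\rho(\omega)-\rho(\omega)\partial\rho(\omega')\bigr)$.

\begin{lemma}\label{lem:dh}
For a triangle, $\md h=e(\omega_1,\omega_2)+e(\omega_2,\omega_3)+e(\omega_3,\omega_1)$.
\end{lemma}

\begin{proof}
We have $h=D\rho(\omega_1)\rho(\omega_2)\rho(\omega_3)$, where $D=\Im(\bar\omega_1\omega_2)/y$ does not depend on $\tau$. With $C=y^2D\,\md\tau/|\omega_1\omega_2\omega_3|^2$ one computes
\[
2i\,\partial h=C\sum_j\frac{\bar\omega_j}{\omega_j},\qquad
\rho(\omega_2)\partial\rho(\omega_1)-\rho(\omega_1)\partial\rho(\omega_2)=C\,\frac{|\omega_3|^2}{\omega_1\omega_2}.
\]
The quantity $\omega_3^2-\omega_1\omega_2$ is invariant under permutations, and $\sum\bar\omega_j=0$. Hence the cyclic sum of $|\omega_3|^2/(\omega_1\omega_2)$ equals $\sum\bar\omega_j/\omega_j$. Now take imaginary parts.
\end{proof}

For real $\varepsilon,\varepsilon'$, let $h_j$, $\rho_2(\omega)$ and $\alpha(\omega,\omega')$ be the coefficients of $\varepsilon^2$ in $h(\omega+\varepsilon w\mathbf e_j)$, $\rho(\omega+\varepsilon w)$ and $e(\omega+\varepsilon w,\omega')$. Let $\beta(\omega,\omega')$ be the coefficient of $\varepsilon\varepsilon'$ in $e(\omega+\varepsilon w,\omega'+\varepsilon'w)$. Then $\alpha$ is even in each argument, while $\beta$ is odd in each argument and antisymmetric. Moreover
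\begin{equation}\label{eq:k}
\alpha(\omega,\omega)=\md k(\omega),\qquad k(\omega):=\tfrac12\rho(\omega)^2\Im(w^2/\omega^2).
\end{equation}
To check this, put $u=w/\omega$, so that $\rho_2=\rho\,(u^2+u\bar u+\bar u^2)$. The derivation $2iy(\omega/\bar\omega)\partial/\partial\tau$ sends $\rho,u,\bar u$ to $\rho,u-\bar u,0$. This gives $2i\,\partial k=\rho\,\partial\rho_2-\rho_2\,\partial\rho$.

Let $\Lambda_j:=\ZZ+j\tau\ZZ$. For either of the marked lattices $(\Lambda_1;\Lambda_2,\Lambda_3)$ and $(\Lambda_3;\Lambda_6,3\Lambda_1)$ define
\[
G(\tau;w):=\sum_{\text{triangles}}(Ph_3+Qh_1)+4\sum\varphi_4\,k,\qquad
U:=\sum\varphi_2\,\rho,\qquad V:=\sum\varphi_4\,\rho_2 .
\]
The sum $U$ is taken over the boxes $|n|,|m|\le M$ with $M\to\infty$. It converges locally uniformly because $\varphi_2$ has mean zero, and so does its derivative because the terms are harmonic. The function $G$ is a real quadratic form in $w$, namely
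\begin{equation}\label{eq:GTheta}
G(\tau;w)=y^2\Im(\Theta w^2)+\Theta'|w|^2
\end{equation}
with $\Theta$ as in \eqref{eq:Theta} and some real $\Theta'=\Theta'(\tau)$. Both markings are preserved by $\Gamma_0(6)$. Writing $w$ in coordinates, we thus have, for $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(6)$,
\begin{equation}\label{eq:equiv}
G\bigl(\gamma\tau;(n,m)\bigr)=G\bigl(\tau;(nd+mb,\,nc+ma)\bigr).
\end{equation}

\begin{proposition}\label{prop:dG}
For both markings, $\md G=\Im(U\,\partial V-V\,\partial U)$.
\end{proposition}

\begin{proof}
Write $\alpha_{ij}=\alpha(\omega_i,\omega_j)$ and $\beta_{ij}=\beta(\omega_i,\omega_j)$. By Lemma~\ref{lem:dh},
\begin{align*}
\md h_3&=\alpha_{12}-\alpha_{13}+\alpha_{23}-\alpha_{21}-\beta_{12},\\
\md h_1&=\alpha_{23}-\alpha_{32}+\alpha_{31}-\alpha_{21}-\beta_{23}.
\end{align*}
Sum over the triangles with all three entries in the box of size $M$. Each term then gives a sum over pairs $\omega,\omega'$ of nonzero vectors in the box, subject to two further conditions: $\omega+\omega'$ lies in the box, and $\omega+\omega'\neq0$.

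The first condition may be dropped with a locally uniform error $o(1)$. For $\beta=O(|\omega|^{-3}|\omega'|^{-3})$ this follows from absolute convergence. For $\alpha=O(|\omega|^{-4}|\omega'|^{-2})$, the vectors $\omega'$ concerned contribute $O(|\omega|^{-3}/M)$ if $\omega$ lies in the box of size $M/2$, and $O(|\omega|^{-4}\log M)$ otherwise.

Because of the factor $I$, the second condition only excludes $\omega_1=0$, $\omega_3=-\omega_2\notin\Lambda'$. There $P=4\varphi_4(\omega_2)$ and $\alpha_{23}-\alpha_{32}=\beta_{23}=0$. By \eqref{eq:k}, the excluded terms are exactly those supplied by $4\sum\varphi_4\,\md k$.

So we may sum over all pairs. The terms $P(\alpha_{12}-\alpha_{13})$ cancel, as $P$ is symmetric in $\omega_2,\omega_3$. The terms $P\beta_{12}$ and $Q\beta_{23}$ sum to zero, as $P$ is even in $\omega_1$ for fixed $\omega_2$, and $Q$ is even in $\omega_3$ for fixed $\omega_2$. The remaining terms $\alpha(\omega,\omega')$ all have $\omega\notin\Lambda'$. Put $a=\one_{\Lambda''}(\omega)$ and $b=\one_{\Lambda''}(\omega')$. Averaging over $\pm\omega'$ replaces $\one_{\Lambda''}(\omega+\omega')$ by $c/2$, where $c=1+3ab-a-b$. The coefficient of $\alpha(\omega,\omega')$ is then
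\begin{align*}
(-2+3c-36ab)+(-6a+6b)&=(1-9a)(1+3b)&&\text{if }\omega'\notin\Lambda',\\
(2-6b+36ab)+(-3c+6a)&=-(1-9a)(1+3b)&&\text{if }\omega'\in\Lambda'.
\end{align*}
In both cases this is $\varphi_4(\omega)\varphi_2(\omega')$, as required.
\end{proof}

\begin{corollary}\label{cor:AL}
We have $\Theta(\Lambda_3;\Lambda_6,3\Lambda_1)=-\frac1{27}\Theta(\Lambda_1;\Lambda_2,\Lambda_3)$.
\end{corollary}

\begin{proof}
Denote the functions for the second marking by a star. Since $\rho$ and $\rho_2$ are homogeneous of degrees $-2$ and $-4$, we have $U^*=U/3$ and $V^*=-V/9$. So $G^*+G/27$ is a quadratic form in $(n,m)$ that does not depend on $\tau$. By \eqref{eq:equiv} it is invariant under $\Gamma_0(6)$, and hence zero. Now use \eqref{eq:GTheta}.
\end{proof}

From now on $G,U,V$ refer to the first marking, and $z:=-64X$. Then
\begin{equation}\label{eq:UV}
U=\frac{2\pi}3\log|z|,\qquad\partial V=-8\pi^4i\,w^2E\,\md\tau .
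\end{equation}
The second formula follows from $\partial\rho_2=3w^2\md\tau/(2i\omega^4)$ and $\sum\varphi_4\,\omega^{-4}=\frac{16\pi^4}3E$. For the first, $\varphi_2$ depends only on $m$ and has mean zero, so we may sum over $n$ first. Poisson summation gives
\[
U=-\frac{4\pi^2}3y+4\pi\log2+4\pi\Re\sum_{m\ge1}\frac{\varphi_2(m\tau)}m\,\frac{q^m}{1-q^m},
\]
which is the expansion of $\frac{2\pi}{3}\log|64X|$.

\subsection{The point of complex multiplication}

Let $\delta:=\sqrt{-15}$, $\theta:=(1+\delta)/2$ and $\OO:=\ZZ[\theta]$. This ring has class number $2$. The prime ideals $\fp=(2,\theta)$, $\fP$ and $\fq=(3,\delta)$ are not principal, and
\[
\fp\fP=(2),\qquad\fp^2=(\theta),\qquad\fq^2=(3),\qquad\fP\fq=(\theta+1).
\]
A fractional ideal $\fc$ has three sublattices of index $2$: the ideals $\fp\fc$ and $\fP\fc$, and a third one which we call $\fc^\flat$. Put $\Theta(\fc):=\Theta(\fc;\fc^\flat,\fq\fc)$ and
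\[
\tau_0:=\frac{\theta+1}3=\frac12+iy_0,\qquad y_0=\frac{\sqrt{15}}6 .
\]
At $\tau=\tau_0$ we have $\Lambda_1=\fq^{-1}$, $\Lambda_3=\OO$, $\Lambda_2=\Lambda_1^\flat$ and $\Lambda_6=\OO^\flat$.

We recall why $z(\tau_0)=1$, a value also used in \cite{bswz}. The product of $|\Delta|$ over the three sublattices of index $2$ of $\Lambda$ is $2^{-24}|\Delta(\Lambda)|^3$, where $\Delta$ is the discriminant function. Also, $N(\fc)^6|\Delta(\fc)|$ depends only on the class of $\fc$. Hence the product of $|\Delta(\fc^\flat)/\Delta(\fc)|$ over the two classes is $2^{-24}$. This product is $|X(\tau_0)|^4$, and $X<0$ on the line $\Re\tau=1/2$.

\begin{theorem}\label{thm:lattice}
We have $\mu_5=\dfrac{135\sqrt{15}}{8\pi^5}\Re\Theta(\OO)$.
\end{theorem}

\begin{proof}
Let $\mathcal C(z)=\int\md\nu(r)/(z-r)$, which is holomorphic off $[0,16]$. Jensen's formula, applied to the fifth step, and Cauchy's formula give
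\[
\mu_5=\frac12\int\log\max(1,r)\,\md\nu(r)=\frac1{4\pi i}\int_\Gamma\mathcal C(z)\log z\,\md z .
\]
Here $\Gamma$ runs counterclockwise around $[1,16]$, from $1-i0$ to $1+i0$. It stays in the right half-plane and meets the real axis vertically at $1$. The interchange of integrals is justified since $\log z/(z-r)$ is bounded for $z\in\Gamma$ and $r\in[0,16]$.

By \eqref{eq:fricke} and \eqref{eq:domb} we have $\mathcal C(z)=\frac34\tau^2Z(\tau)$ for $z=z(\tau)$ with $\tau$ on the imaginary axis. By \eqref{eq:ram}, the map $\tau\mapsto z$ is a covering over $\mathbb C\setminus\{0,4,16\}$. So $\tau$ extends from the negative real axis to $\mathbb C\setminus[0,\infty)$. Near $z=0$ we have $z\sim-64q$, so the lower and upper edges of $(0,1]$ correspond to $\Re\tau=\frac12$ and $\Re\tau=-\frac12$. For $y\ge y_0$ we have $|q|<0.018$, so $z(\frac12+iy)$ stays below $4$ and is monotonic. Thus $1-i0$ and $1+i0$ correspond to $\tau_0$ and $\tau_0-1$.

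The path $\Gamma$ crosses $(16,\infty)$ once, and $z=\infty$ corresponds to the cusp $0$. Hence $\Gamma$ lifts to a path from $\tau_0$ to $\gamma(\tau_0-1)$, where $\gamma=\left(\begin{smallmatrix}1&0\\ \pm6&1\end{smallmatrix}\right)$. Along this path $\mathcal C(z)\,\md z=-96\pi i\,\Phi$, where $\Phi:=\tau^2E\,\md\tau$. So
\[
\mu_5=-24\int\bigl(\log|z|\,\Re\Phi-\arg z\,\Im\Phi\bigr).
\]
Take $w=\tau$, that is $(n,m)=(0,1)$. By \eqref{eq:UV},
\[
\md V=16\pi^4\Im\Phi,\qquad\Im\partial V=-8\pi^4\Re\Phi,\qquad\Im\partial U=\tfrac\pi3\,\md\arg z .
\]
Since $\arg z=0$ at both ends, integration by parts and Proposition~\ref{prop:dG} give $\mu_5=\frac9{2\pi^5}\int\md G$. By \eqref{eq:equiv} and \eqref{eq:GTheta}, and because $|\tau_0-1|=|\tau_0|$,
\[
\int\md G=G(\tau_0;\tau_0-1)-G(\tau_0;\tau_0)=-2y_0^3\Re\Theta(\fq^{-1}).
\]
Finally $\Theta(\fq^{-1})=-27\,\Theta(\OO)$ by Corollary~\ref{cor:AL}, and $y_0^3=5\sqrt{15}/72$.
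\end{proof}

\section{Reducing the lattice sum}\label{sec:reduce}

Let $L:=L(f_3,4)$. In view of Theorem~\ref{thm:lattice}, identity \eqref{eq:five} follows from:

\begin{theorem}\label{thm:reduce}
We have $\Theta(\OO)=\frac52L$.
\end{theorem}

\subsection{Normalized sums}

The form $f_3$ belongs to the Hecke character $\psi$ with $\psi((\lambda))=\lambda^2$ and $\psi(\fp)=\theta$. Indeed both expansions begin $q+q^2-3q^3-3q^4+5q^5-3q^6$, which reaches the Sturm bound. Put $c(\fa):=\overline{\psi(\fa)}/N(\fa)^4$. Then $c((\lambda))=\lambda^{-4}\bar\lambda^{-2}$ and
\[
c(\fp)=\frac{\bar\theta}{16},\qquad c(\fP)=\frac\theta{16},\qquad c(\fq)=-\frac1{27},\qquad c(2)=\frac1{64}.
\]
Summing $c$ over all integral ideals gives $L$. With $\fc$ running over the two ideal classes, it follows that
\begin{equation}\label{eq:single}
\frac1{2L}\sum_{\fc}\frac1{c(\fc)}\sum_{0\ne t\in\fc\fa}t^{-4}\bar t^{-2}=c(\fa).
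\end{equation}
For an $\OO$-lattice $\mathcal L$ of triples with sum zero, define the quadratic form
\[
\br{\mathcal L}(\xi):=\frac1{2L}\sum_{\fc}\frac1{c(\fc)}\sum_{\text{triangles }\omega\in\fc\mathcal L}\Omega[\xi](\omega).
\]
We write $(\fa_1,\fa_2,\fa_3)$ for the lattice given by $\omega_j\in\fa_j$, and $1$ for $\OO$. The following rules will be used freely.
\begin{itemize}
\item We have $\br{\fb\mathcal L}=c(\fb)\br{\mathcal L}$.
\item Permuting the $\fa_j$ together with the $\xi_j$ multiplies $\br{\fa_1,\fa_2,\fa_3}$ by the sign of the permutation.
\item Conjugating the $\fa_j$ conjugates the components $\br{\fa_1,\fa_2,\fa_3}_j$.
\end{itemize}
Of three elements of $\mathbb F_2$ with sum zero, either one or all vanish. So if $\mathfrak r\in\{\fp,\fP\}$ is prime to the $\fa_j$, then
\begin{equation}\label{eq:hecke}
\br{\mathfrak r\fa_1,\fa_2,\fa_3}+\br{\fa_1,\mathfrak r\fa_2,\fa_3}+\br{\fa_1,\fa_2,\mathfrak r\fa_3}=(1+2c(\mathfrak r))\br{\fa_1,\fa_2,\fa_3}.
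\end{equation}
By antisymmetry, $\br{1,1,1}=0$ and $\br{\fa,1,1}$ is a multiple of $\xi_2^2-\xi_3^2$. We define $s(\fa)$ and $t_j(\fa)$ by
\[
\br{\fa,1,1}=s(\fa)(\xi_2^2-\xi_3^2),\qquad t_j(\fa):=\br{\fq,\fa,1}_j,\qquad t_0:=t_1+t_3-t_2 .
\]

\begin{lemma}\label{lem:target}
We have
\[
\frac{\Theta(\OO)}L=\frac1{12}+T(2)-\Re T(\fp),\qquad T(\fa):=-\tfrac43s(\fa)+12s(\fa\fq)+12t_2(\fa).
\]
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:AL}, $\Theta(\OO)/L=\frac1{2L}\sum_\fc\Theta(\fc)/c(\fc)$. On $\fc$ put $\chi=\one_{2\fc}-\frac12\one_{\fp\fc}-\frac12\one_{\fP\fc}$. This is $0$ on $\fc^\flat$ and $-\frac12$ elsewhere, so
\[
I=\chi(\omega_1)-\chi(\omega_2)-\chi(\omega_3),\qquad\varphi_4=-2\chi\,(1-9\cdot\one_{\fq\fc}).
\]
By \eqref{eq:single} the second sum in \eqref{eq:Theta} contributes $-4\cdot(\frac1{64}-\frac1{32})\cdot\frac43=\frac1{12}$.

In the first sum replace $\chi$ by $\one_{\fa\fc}$, for $\fa=2,\fp,\fP$. The weights $I$, $I\epsilon_1\epsilon_2$ and $I\epsilon_1$, summed against $\Omega_3$, give $2s(\fa)$, $2c(\fq)s(\fa)$ and $s(\fa\fq)-t_3(\fa)+t_2(\fa)$. The weight $I\epsilon_2$, summed against $\Omega_1$, gives $-t_2(\fa)-s(\fa\fq)-t_3(\fa)$. With the coefficients $-2,-36,6,-6$ these add up to $T(\fa)$.
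\end{proof}

\subsection{Relations from tetrahedra}

Fix a triangle $d=(d_1,d_2,d_3)$ with entries in $\mathbb Q(\delta)$. For any triple $\omega$ with sum zero put $\omega_0:=d_1\omega_2-d_2\omega_1$. This expression is invariant under cyclic shifts of the indices. The four linear forms $\omega_0,\dots,\omega_3$ are the vertices of an ideal tetrahedron, and its three new faces are
\[
F_1\omega=(\omega_0,d_3\omega_2,-d_2\omega_3),\quad
F_2\omega=(\omega_0,d_1\omega_3,-d_3\omega_1),\quad
F_3\omega=(\omega_0,d_2\omega_1,-d_1\omega_2).
\]
Let $n_j:=|d_1d_2d_3/d_j|^2$ and $W(\xi):=\Omega[\xi](d)$.

\begin{proposition}\label{prop:tetra}
Let $\mathcal L=(\fa_1,\fa_2,\fa_3)$ and $\fb=\bigcap_jd_j^{-1}\fa_j$. Then
\[
\br{\mathcal L}(\xi)=\sum_{j=1}^3n_j\br{F_j\mathcal L}(F_j\xi)+C,
\]
where
\begin{align*}
C={}&c(\fb)\,W(\xi)+n_1\,c(\fa_2\cap\fa_3)\,W(\xi_0,-d_2\xi_3,d_3\xi_2)\\
&+n_2\,c(\fa_3\cap\fa_1)\,W(d_1\xi_3,\xi_0,-d_3\xi_1)+n_3\,c(\fa_1\cap\fa_2)\,W(-d_1\xi_2,d_2\xi_1,\xi_0).
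\end{align*}
\end{proposition}

\begin{proof}
Write $u\wedge v=\bar uv-u\bar v$ and $B_j=d_j/(\omega_0\omega_j)$. Then $B_2-B_3=1/(\omega_2\omega_3)$, and cyclically. Hence
\[
\Omega(\omega)=(B_2-B_3)\wedge(B_3-B_1)=B_2\wedge B_3+B_3\wedge B_1+B_1\wedge B_2=\sum_jn_j\Omega(F_j\omega).
\]
Differentiate, and sum over the points with $\omega_0\omega_1\omega_2\omega_3\ne0$.

The sum $\br{\mathcal L}$ contains in addition the points with $\omega_0=0$. These are the $td$ with $0\neq t\in\fc\fb$, and they contribute $c(\fb)W(\xi)$ by \eqref{eq:single}. The sum $\br{F_1\mathcal L}$ contains in addition the images $t(d_1,d_3,d_2)$ of the points $(0,t,-t)$. Since $\Omega$ is alternating, they contribute $-c(\fa_2\cap\fa_3)W(\xi_0,-d_2\xi_3,d_3\xi_2)$. The other two faces are alike.
\end{proof}

We use four tetrahedra. For them \eqref{eq:Om3} gives the following components, from which each constant $C$ below is obtained by \eqref{eq:comp}.
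\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccc}
d&W_1&W_2&W_3\\\hline
(-2,1,1)&0&-\frac38&\frac38\\
(3,-1,-2)&\frac1{24}&-\frac5{216}&\frac2{27}\\
(1,-\bar\tau_0,-\tau_0)&-\frac{9\delta}{16}&\frac{3(39+7\delta)}{32}&-\frac{3(39-7\delta)}{32}\\
(\theta,-\theta-1,1)&\frac{45+13\delta}{576}&\frac{27+13\delta}{768}&\frac{129-17\delta}{2304}
\end{array}
\]
In each application, $F_j\mathcal L$ is visibly contained in the lattice we state. Equality holds because the covolumes agree, as $F_j$ multiplies covolume by $n_j$.

\begin{lemma}\label{lem:flat}
Let $\fa\in\{1,\fp,\fP,2\}$ and $\fa'=2\fa^{-1}$. Put $v:=t_1-3t_3+\frac19$. Then
\begin{align}
t_0(\fa)&=8c(\fa)\Bigl(2s(\fa'\fq)+t_1(\fa')-t_3(\fa')-\tfrac89s(\fa')+\tfrac7{18}\Bigr),\label{eq:F}\\
v(\fa)&=8c(\fa)\,v(\fa').\label{eq:G}
\end{align}
\end{lemma}

\begin{proof}
Take $d=(-2,1,1)$, $\mathcal L=(\fa,\fq,1)$ and $\xi=\mathbf e_1$. Then $\fb=\fq$ and $C=\frac{56}9c(\fa)$. The faces are $(\fa,\fq,1)$, $\fa\mathcal M$ and $\fa(1,1,\fa'\fq)$, where $\mathcal M$ is the sublattice of $(1,\fa',1)$ on which $\omega_1\equiv\omega_3\bmod\fq$. The four lines in $\mathbb F_3^2$ cover the origin four times and every other point once, so
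\[
\br{\mathcal M}=\tfrac89\br{1,\fa',1}-\br{\fq,\fa',1}-\br{1,\fa'\fq,1}-\br{1,\fa',\fq}.
\]
Proposition~\ref{prop:tetra} reads
\[
-t_2(\fa)=-(t_3+t_0+t_1)(\fa)+16c(\fa)\bigl(\br{\mathcal M}_3+s(\fa'\fq)\bigr)+C,
\]
with $\br{\mathcal M}_3=-\frac89s(\fa')-t_3(\fa')+s(\fa'\fq)+t_1(\fa')$. This is \eqref{eq:F}.

Next take $d=(3,-1,-2)$, $\mathcal L=(\fq,1,\fa)$ and $\xi=(1,0,-1)$. Then $\fb=\OO$ and $C=(8c(\fa)-1)/27$. The faces are $\fa(\fq,\fa',1)$, $\fa\fq(1,\fq,\fa')$ and $\fq(\fa,1,\fq)$. We get
\[
-t_3(\fa)=4c(\fa)t_2(\fa')-\tfrac43c(\fa)(9t_3-3t_0+t_1)(\fa')-\tfrac13t_1(\fa)+C,
\]
which is \eqref{eq:G}.
\end{proof}

From now on $s$ and $t_j$ without argument mean $s(\fp)$ and $t_j(\fp)$. We also abbreviate the real numbers
\[
p:=s(2),\qquad r:=s(\fq),\qquad u:=t_3(2).
\]

\begin{lemma}\label{lem:cm}
We have
\begin{align}
\tfrac34\theta t_3+\tfrac32\tau_0\bar t_0+t_1-\bar t_1&=\tfrac23\bigl((1+\tfrac\theta8)s-p\bigr)+\tfrac{79+14\delta}{144},\label{eq:B}\\
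t_2(2)+\theta u&=(1+\tfrac\theta8)(t_2+\theta t_3)-\tfrac{4-\theta}{16}r-\tfrac{4+3\theta}{24}s+\tfrac{4+\theta}{18}\bar s+\tfrac{81+61\delta}{1728}.\label{eq:Z}
\end{align}
\end{lemma}

\begin{proof}
Note that $(\tau_0)=\fP\fq^{-1}$, $|\tau_0|^2=\frac23$ and $\tau_0^2=-\bar\theta/3$. Take $d=(1,-\bar\tau_0,-\tau_0)$ and $\mathcal L=(1,1,1)$, so that $\fb=\fq$. The faces are $\fq^{-1}$ times $(1,\fP,\fp)$, $(1,\fq,\fP)$ and $(1,\fp,\fq)$. For $\xi=d$ and $\xi=(1,0,-1)$ the constants are $C=\frac{17\delta}{36}$ and $C=\frac{-7+169\delta}{96}$. Put $R_j=\br{\fP,\fp,1}_j$. After division by $18$ the two relations read
\begin{align*}
\tfrac8{27}R_3+\tau_0^2\bar t_3-\bar\tau_0^2t_3&=\tfrac{17\delta}{648},\\
\bar\tau_0^2\bigl(\tfrac23R_1+\bar t_1-t_1\bigr)+\bar t_3-\bar\tau_0\bar t_0&=\tfrac{-7+169\delta}{1728}.
\end{align*}
The third component of \eqref{eq:hecke}, for $\mathfrak r=\fP$ and $\br{\fp,1,1}$, is $p-R_3+R_1=(1+\frac\theta8)s$. Eliminating $R_1$ and $R_3$ gives \eqref{eq:B}.

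For \eqref{eq:Z}, put $A_j=\br{\fq,\fp,\fP}_j$ and $Y_j=\br{1,\fP\fq,\fp}_j$. By \eqref{eq:hecke}, for $\mathfrak r=\fP$ and $\br{\fq,\fp,1}$,
\begin{equation}\label{eq:AY}
t_2(2)+\theta u=(1+\tfrac\theta8)(t_2+\theta t_3)-(A_2+\theta A_3)-(Y_3+\theta Y_1).
\end{equation}
Keep the same $d$, and take $\mathcal L=(\fq,\fp,\fP)$ and $\xi=\mathbf e_3$. Then $\fb=\fq$, and the faces are $2\fq^{-1}(\fq,1,1)$, $\fP(\fp,1,1)$ and $\fp(\fP,1,1)$. We obtain
\[
A_3=\tfrac{\bar\theta}{16}r+\tfrac1{18}s-\tfrac{7-3\theta}{72}\bar s+C,\qquad C=\tfrac{162-41\delta}{1728}.
\]
Since $A_2=-\bar A_3$, it follows that
\[
A_2+\theta A_3=\tfrac{4-\theta}{16}r+\tfrac{4+7\theta}{72}s-\tfrac{4+\theta}{18}\bar s+\tfrac{453+39\delta}{3456}.
\]
Finally let $\lambda=\theta+1$, and take $d=(\theta,-\lambda,1)$, $\mathcal L=(\fp,1,1)$ and $\xi=d$. Then $\fb=\OO$, and the faces are $(\fp,1,\fP\fq)$, $\fp(1,\fp,1)$ and $\fp(1,\fP\fq,\fp)$. We obtain
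\[
(\lambda^2-1)s=6\lambda^2Y_3+\theta s+6\theta\lambda^2Y_1+C,\qquad C=\tfrac{-1515+227\delta}{192}.
\]
As $\lambda^2=-3\bar\theta$, this says that $Y_3+\theta Y_1=\frac{4+\theta}{36}s-\frac{615+161\delta}{3456}$. Substituting in \eqref{eq:AY} gives \eqref{eq:Z}.
\end{proof}

\subsection{The evaluation}

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
We have $s(1)=0$ and $(t_0,t_1,t_3)(1)=(2r,0,r)$. Relation \eqref{eq:G} for $\fa=1$, and \eqref{eq:F} for $\fa=2$ and $\fa=1$, give
\[
t_1(2)=3u-\tfrac38r-\tfrac7{72},\qquad t_0(2)=\tfrac18r+\tfrac7{144},\qquad s(2\fq)=\tfrac49p-u+\tfrac5{16}r-\tfrac7{48}.
\]
Hence
\begin{equation}\label{eq:t22}
t_2(2)=4u-\tfrac12r-\tfrac7{48}.
\end{equation}
The third component of \eqref{eq:hecke}, for $\mathfrak r=\fp$ and $\br{\fq,1,1}$, gives
\begin{equation}\label{eq:spq}
s(\fp\fq)=(1+\tfrac{\bar\theta}8)r+t_1-t_0 .
\end{equation}
Write $s=a+b\delta$ and $t_j=a_j+b_j\delta$ with real coefficients. Lemma~\ref{lem:target} becomes
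\begin{equation}\label{eq:goal}
\Theta(\OO)/L=-\tfrac{41}{12}+4p+\tfrac43a+36u-15r-12(2a_1+a_3-2a_0).
\end{equation}

Take \eqref{eq:F} for $\fa=\fP$, multiply by $\bar\theta/2$, insert \eqref{eq:spq}, and take the real part. Take also \eqref{eq:G} for $\fa=\fp$, and split \eqref{eq:B} into real and imaginary parts. This gives
\begin{align}
3a_1-a_3&=\tfrac14(9a_0-15b_0)+\tfrac89a-\tfrac{17}8r-\tfrac7{18},\label{eq:1}\\
a_1-3a_3+5(b_1-3b_3)&=-\tfrac19,\label{eq:2}\\
\tfrac38(a_3-15b_3)+\tfrac14(3a_0+15b_0)&=\tfrac1{24}(17a-15b)-\tfrac23p+\tfrac{79}{144},\label{eq:3}\\
\tfrac38(a_3+b_3)+\tfrac14(a_0-3b_0)+2b_1&=\tfrac1{24}(a+17b)+\tfrac7{72}.\label{eq:4}
\end{align}
Next insert \eqref{eq:t22} in \eqref{eq:Z} and divide by $4+\theta$. The result is
\[
u=\tfrac{21-\delta}{96}(t_2+\theta t_3)+\tfrac1{16}r-\tfrac{9+\delta}{144}s+\tfrac1{18}\bar s+\tfrac{163+9\delta}{3456}.
\]
Here $t_2+\theta t_3=M+N\delta$ with
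\[
M=a_1-a_0+\tfrac12(3a_3-15b_3),\qquad N=b_1-b_0+\tfrac12(a_3+3b_3).
\]
Since $u$ is real,
\begin{align}
96u&=21M+15N+6r-\tfrac23(a-15b)+\tfrac{163}{36},\label{eq:5}\\
21N-M&=\tfrac23(a+17b)-\tfrac14.\label{eq:6}
\end{align}

In \eqref{eq:goal} eliminate $u$ by \eqref{eq:5} and $p$ by \eqref{eq:3}. Then $b$ disappears, and $a,r$ occur only in the combination $\frac{16}3a-\frac{51}4r$, which \eqref{eq:1} removes. We are left with
\[
\Theta(\OO)/L=\tfrac{125}{32}+\tfrac{15}8J,\qquad J:=(a_1-3a_3)+3(b_1-3b_3)-(a_0+3b_0).
\]
Eliminating $a+17b$ between \eqref{eq:4} and \eqref{eq:6} gives
\[
3(a_0+3b_0)+(a_1-3a_3)+11(b_1-3b_3)=\tfrac{65}{36}.
\]
Subtracting four times \eqref{eq:2}, we find $-3J=\frac94$. Therefore $\Theta(\OO)/L=\frac{125}{32}-\frac{45}{32}=\frac52$.
\end{proof}

Theorems~\ref{thm:lattice} and~\ref{thm:reduce} give $\mu_5=\frac{675\sqrt{15}}{16\pi^5}L(f_3,4)$, which is \eqref{eq:five}. This completes the proof of Theorem~\ref{thm:main}.

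\begin{remark}
All the relations of this section are exact. None was found by integer relation detection, and the conjectured constants in \eqref{eq:five} and \eqref{eq:six} are not used anywhere. Their agreement with the outcome is thus an independent check on the arithmetic.\qede
\end{remark}

\end{document}
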